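\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[headings]{fullpage}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ob}{ob}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\title{Elliptic curves with prescribed $j$-invariant on hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

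\begin{document}

\begin{abstract}
We prove that on a very general polarized hyperk\"ahler manifold with $b_2\geq 7$, the curves birational to any given elliptic curve are Zariski dense. This covers all known deformation types and all polarizations. The number of isolated curves of this kind grows exponentially with the degree. For a comeagre set of manifolds, these curves are also dense in the Euclidean topology. The curves are obtained by smoothing combs on a deformation that carries two Lagrangian fibrations.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective hyperk\"ahler manifold of dimension $2n\geq 4$, let $h$ be a primitive ample class, and let $\cM$ be the connected component of the moduli space containing $(X,h)$. We call $(X,h)$ \emph{very general} if it lies on no proper subvariety of $\cM$ defined over $\Qbar$. Given a complex elliptic curve $E$, an \emph{$E$-curve} is an integral curve in $X$ whose normalization is isomorphic to $E$. It is \emph{isolated} if the map $E\to X$ has no deformations other than translations of the source.

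Genus one curves in $X$ are expected to move in one-parameter families. One therefore expects finitely many $E$-curves in each degree, and the problem is to decide whether they exist and how many there are. Our first result shows that every elliptic curve occurs.

\begin{mainthm}\label{thmA}
Let $(X,h)$ be very general with $b_2(X)\geq 7$. For every elliptic curve $E$, the $E$-curves are Zariski dense in $X$. More precisely, for every $d\geq 1$ there is an isolated $E$-curve that lies on no member of $|dh|$.
\end{mainthm}

\noindent The hypothesis on $b_2$ holds for manifolds of $\mathrm{K3}^{[n]}$, generalized Kummer, OG6 and OG10 type. The same construction gives the order of growth of the count. Let $N_E(\delta)$ be the number of isolated $E$-curves of $h$-degree at most $\delta$.

\begin{mainthm}\label{thmB}
In the situation of Theorem~\ref{thmA}, there are constants $\gamma_1,\gamma_2>0$ such that
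\[
e^{\gamma_1\delta}\leq N_E(\delta)\leq e^{\gamma_2\delta}\qquad\text{for all large }\delta .
\]
\end{mainthm}

\begin{mainthm}\label{thmC}
Suppose $b_2\geq 7$. For all $(X,h)$ in a comeagre subset of $\cM$, and for every $E$, the $E$-curves are dense in $X$ for the Euclidean topology.
\end{mainthm}

\subsection{Further discussion}
On K3 surfaces, genus one curves were constructed by Bogomolov--Mumford and Mori--Mukai \cite{MM}. Chen and Lewis studied Euclidean density \cite{CL}, and Chen and Gounelas found families with varying $j$-invariant on every projective K3 surface \cite{CG}. In higher dimension the closest work is that of Nesterov and Oberdieck \cite{NO}. They show that the Fano variety of lines on a general cubic fourfold contains $3780$ elliptic curves of minimal degree with a given general $j$-invariant. For other hyperk\"ahler varieties, they express the count in minimal degree through Gromov--Witten invariants, subject to a transversality statement. Our theorems concern actual curves and require no transversality hypothesis. They give no exact counts, and they say nothing about a particular $X$, such as one defined over $\Qbar$. For rational curves, see \cite{CMP}.

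We specialize $X$ to a manifold $X_0$ of Picard rank two with two Lagrangian fibrations. Some fibres of the first fibration contain elliptic curves, and the singular fibres of the second contain rational curves. Neither class stays algebraic on $X$, but a comb with an elliptic handle and the right number of rational teeth has class proportional to $h$. Deforming a reducible curve out of a Noether--Lefschetz locus is a classical method \cite{MM,BrL,BHT}, usually justified by a dimension count \cite{Ran}. That count does not suffice here, since the combs move in a family of dimension $n$ rather than $1$. We compute the first order obstruction and find that it is the differential of an explicit function on the space of translates of the handle. We then distribute the teeth so that this function has a nondegenerate critical point.

The choice of $X_0$ follows an idea of Amerik and Verbitsky \cite{AV17}. Our study of its monodromy is close to work of van Geemen--Voisin \cite{vGV}, Kim--Laza--Martin \cite{KLM} and Varvak \cite{Var}, and we use the Ax--Schanuel theorem in the manner of Andr\'e--Corvaja--Zannier \cite{ACZ}. For deformation types other than the four known ones, the existence of the two fibrations rests on the recent preprints \cite{EM,OAIa,OAIb}.

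\section{Manifolds with two Lagrangian fibrations}

Fix $\cM$ with $b_2\geq 7$. We write $\omega$ for the symplectic form and $q$ for the Beauville--Bogomolov--Fujiki form, and we use $q$ to identify $H_2(X,\QQ)$ with $H^2(X,\QQ)$.

\subsection{The Picard lattice}
We need two general results.

\begin{theorem}\label{inputs}
Let $X$ be a projective hyperk\"ahler manifold of dimension $2n$ with $b_2\geq 5$.
\begin{enumerate}[(1)]
\item There is a constant $K$, depending only on the deformation type, such that the K\"ahler cone is the positive cone whenever no $v\in\Pic X$ satisfies $-K\leq q(v)<0$.
\item Every nonzero nef class $\ell\in\Pic X$ with $q(\ell)=0$ is a positive multiple of $\pi^*\mathcal O(1)$ for an equidimensional Lagrangian fibration $\pi\colon X\to\PP^n$.
\end{enumerate}
\end{theorem}

\noindent Part (1) is due to Amerik and Verbitsky \cite{AV20}, see \cite[Section 2]{AV17}. For the known deformation types, part (2) is proved in \cite{BM,Mar14,Mat17,Yos,MR,MO}. In general, semiampleness is proved in \cite{EM,OAIa} and the base is identified in \cite{OAIb}. Equidimensionality is due to Matsushita \cite{Mat00}.

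The lattice $h^\perp$ is indefinite of rank at least $6$. By Meyer's theorem it contains isotropic vectors $u,u'$ with $c_0:=q(u,u')>0$. For an integer $a>0$, set
\[
\ell=u'+2c_0a\,h-2c_0q(h)a^2\,u,\qquad m=q(h,\ell)=2c_0a\,q(h),\qquad \ell'=2m\,h-q(h)\,\ell .
\]
Then $q(h,\ell')>0$, and
\begin{equation}\label{pairings}
q(\ell)=q(\ell')=0,\qquad q(\ell,\ell')=2m^2,\qquad q(\ell,u)=c_0,\qquad q(\ell',u)=-c_0q(h).
\end{equation}
Let $\Lambda$ be the primitive sublattice spanned rationally by $h$ and $\ell$.

\begin{lemma}
If $m$ is large, no $v\in\Lambda$ satisfies $-K\leq q(v)<0$.
\end{lemma}

\begin{proof}
Write $v=xh+y\ell$. Pairing with $u$ gives $c_0y\in\ZZ$, and then $c_0x\in\ZZ$ because $h$ is primitive. We have $q(v)=x\,(xq(h)+2ym)$. If $-K\leq q(v)<0$, then $y\neq0$ and both factors have absolute value at most $c_0K$. Hence $2m\leq c_0^2K(1+q(h))$.
\end{proof}

Take $m$ large. Choose a very general period orthogonal to $\Lambda$ in the connected component of the period domain of $h^\perp$ that corresponds to $\cM$. By surjectivity of the period map it belongs to a deformation $X_0$ with $\Pic X_0=\Lambda$. By Theorem~\ref{inputs}(1), $h$ is ample and $\ell,\ell'$ are nef on $X_0$. The pair $(X_0,h)$ lies in $\cM$ by \cite[Section 7]{Mar11}. We call it a \emph{double fibration of level $m$}, and we write
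\[
\pi,\ \pi'\colon X_0\longrightarrow \PP^n
\]
for the fibrations given by $\ell$ and $\ell'$. The Hodge structure $T=\Lambda^\perp_\QQ$ is irreducible of rank at least $5$, with Hodge group $\mathrm{SO}(T)$.

\begin{lemma}\label{dense}
The double fibrations of level greater than any given bound are dense in $\cM$ for the Euclidean topology.
\end{lemma}

\begin{proof}
The discriminant of $\Lambda$ is unbounded as $m$ grows. The points in question are therefore the very general points of infinitely many distinct Noether--Lefschetz divisors. The union of such divisors is dense by \cite{CU}.
\end{proof}

\begin{lemma}\label{degree}
If $2m>c_0d(n+1)q(h)$, no member of $|dh|$ contains a smooth fibre of $\pi$.
\end{lemma}

\begin{proof}
Write $\pi^*\mathcal O(1)=\lambda\ell$, so that $\lambda\geq1/c_0$ by \eqref{pairings}. Suppose that a member of $|dh|$ contains the fibre over $b$. Intersecting it with the preimage of a general line through $b$ gives $d\,\ell^{n-1}h^{n+1}\geq\lambda\,\ell^nh^n$. By the Fujiki relation, $\ell^nh^n/\ell^{n-1}h^{n+1}=2m/((n+1)q(h))$, which contradicts the hypothesis.
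\end{proof}

\subsection{Singular fibres}
The rest of this section applies equally to $\pi$ and $\pi'$, and we write it for $\pi$. Let $A=A_b$ be a smooth fibre, let $V=H^1(A,\CC)$, and let $\Gamma\subset\mathrm{Sp}(V)$ be the monodromy group. Restriction to $A$ kills $\ell$. It also kills $\omega$, hence all of $T$. Thus
\begin{equation}\label{rankone}
\text{the image of } H^2(X_0,\CC)\to H^2(A,\CC)\text{ is spanned by }h .
\end{equation}
By the global invariant cycle theorem \cite{Del}, $(\bigwedge^2V)^\Gamma$ is one-dimensional.

A prime divisor that does not dominate $\PP^n$ restricts to zero on $A$, so its class is a multiple of $\ell$. It has degree zero on all curves in fibres, and so it contains every fibre that it meets. Hence, for a prime divisor $\Delta\subset\PP^n$, we have $\pi^*\Delta=\mu D_\Delta$ with $D_\Delta$ prime.

Near a general point of $\Delta$, adjoin a $\mu$-th root $s$ of an equation of $\Delta$ and normalize the base change. The result is \'etale over $X_0$. It is therefore a Lagrangian fibration with smooth total space, and its general fibre $F$ over $\{s=0\}$ is reduced. Let $T_\Delta\in\Gamma$ be its monodromy around $\{s=0\}$. This is the image of a meridian of $D_\Delta$. Since $X_0$ is simply connected, the conjugates of the elements $T_\Delta$ generate $\Gamma$.

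\begin{lemma}\label{local}
The operator $T_\Delta-1$ has rank at most $2$, and $-1$ is not an eigenvalue of $T_\Delta$. If $T_\Delta\neq1$, then $D_\Delta$ is covered by rational curves contained in fibres, and the normalization $f\colon\PP^1\to X_0$ of a general one is of one of two kinds.
\begin{itemize}
\item {\sc Immersed.} The differential of $f$ has no zero.
\item {\sc Cuspidal.} It has a single zero $\zeta=0$. In Darboux coordinates, $f'=\zeta g(\zeta)$ with $\omega(g,g')(0)\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $F$ is singular. Let $s,w_1,\dots,w_{n-1}$ be coordinates on the base. We use the following facts from \cite[Theorem 1.3 and Section 2]{HO}. The normalization $Y$ of each component of $F$ is a $\PP^1$-bundle over a torus of dimension $n-1$. The Hamiltonian vector fields of the $w_i$ are pointwise independent along $F$, and their orbits on $Y$ are transverse to the rulings.

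Complete the $w_i$ to local Darboux coordinates $(x_1,x_2,w_i,w_i^*)$. Then $s$ is independent of the $w_i^*$, so $F$ is locally the product of $\CC^{n-1}$ with a reduced curve in the $(x_1,x_2)$-plane. The dualizing sheaf of $F$ is trivial, so the conductor divisor on $Y$ is anticanonical and has degree $2$ on a ruling. Each branch of the plane curve thus has conductor at most $2$, and its singularities are of type $A_1$, $A_2$, $A_3$ or $D_4$. A ruling projects locally isomorphically onto the normalization of a branch, and it passes over a cusp at most once. This gives the description of $f$.

The eigenvalues of the Milnor monodromies of these four singularities are $1$ and primitive roots of unity of order $3$, $4$ or $6$. By the nearby cycle spectral sequence, $-1$ is not an eigenvalue of $T_\Delta$.

Finally, the Hamiltonian flows of all $n$ coordinates define an action of $\CC^n$. The part of $Y$ over the smooth locus of $F$ is an orbit $\CC^n/P$. The group $P$ surjects onto $H_1(Y,\ZZ)$, so it has rank at least $2n-2$. By the implicit function theorem, each element of $P$ extends to a single-valued period of the nearby fibres. Hence the invariants of $T_\Delta$ have rank at least $2n-2$.
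\end{proof}

\subsection{Monodromy}
For $v\in T_b\PP^n$, let $\theta_v\colon H^{1,0}(A)\to H^{0,1}(A)$ be the derivative of the period map, extended by zero to an endomorphism of $V$. Contraction with $\omega$ gives an isomorphism $v\mapsto v^\flat$ from $T_b\PP^n$ to $H^{1,0}(A)$. By Donagi and Markman \cite{DM}, $\theta_v(w^\flat)=\theta_w(v^\flat)$.

\begin{proposition}\label{monodromy}
The group $\Gamma$ is Zariski dense in $\mathrm{Sp}(V)$, and the period map of $\pi$ is generically finite. In particular, the very general fibre is a simple abelian variety.
\end{proposition}

\begin{proof}
Suppose first that $\Gamma$ is finite. Then there is a dominant, generically finite rational map $A\times Y\dashrightarrow X_0$ with $Y$ smooth and projective. The pullback of $\omega$ is generically nondegenerate and vanishes on $A$. Its mixed K\"unneth component is therefore nonzero, and we get a nonzero morphism of Hodge structures
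\begin{equation}\label{kunneth}
T\otimes H^1(A)^\vee\longrightarrow H^1(Y).
\end{equation}
The group $\Gamma$ preserves $H^{1,0}(A)$, and acts irreducibly on it because $(\bigwedge^2V)^\Gamma$ is a line. The Hodge group of $A$ commutes with $\Gamma$, so it has dimension at most $4$.

The complexified Hodge Lie algebra of $H^1(A)\oplus H^1(Y)$ is reductive and surjects onto the simple algebra $\mathfrak{so}(T_\CC)$, whose dimension is at least $10$. It splits as $\mathfrak{so}(T_\CC)\oplus\mathfrak r$, where the first summand acts trivially on $H^1(A)$ and the second acts trivially on $T$. The complexified image of \eqref{kunneth} then contains $T_\CC\otimes U$ for a nonzero $\mathfrak r$-module $U$. The Hodge grading takes at least three values on this space and only two on $H^1(Y)$, a contradiction. So $\pi$ is not isotrivial, and its period map is generically finite by \cite{vGV} or \cite[Theorem 1]{Bak}.

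Let $\fg$ be the Lie algebra of the Zariski closure of $\Gamma$. It is semisimple \cite{Del}. By the theorem of the fixed part, $\theta_v$ kills all $\fg$-invariant tensors, so $\theta_v\in\fg$. Setting $\psi_x=\theta_v$, where $v^\flat$ is the $(1,0)$-part of $x$, gives a nonzero element of the first prolongation
\[
\fg^{(1)}=\{\psi\in\operatorname{Hom}(V,\fg):\psi_xy=\psi_yx\}.
\]

The group $\Gamma$ permutes the $\fg$-isotypic summands of $V$. Suppose that some $T_\Delta$ moves a summand $V_1$, necessarily of dimension at least $2$. Since $T_\Delta-1$ has rank at most $2$, the orbit of $V_1$ has length two and $T_\Delta^2=1$ on $V_1$. Then $-1$ is an eigenvalue, contrary to Lemma~\ref{local}. So all isotypic summands are $\Gamma$-stable. As $(\bigwedge^2V)^\Gamma$ is a line, $V$ is isotypic or is the sum of two dual isotypic summands.

If $V$ were a reducible $\fg$-module, we could therefore write $V=V'\oplus V''$ with $\fg$ faithful on both. For $\psi\in\fg^{(1)}$, $x\in V'$ and $y\in V''$, we would have $\psi_xy=\psi_yx\in V'\cap V''=0$, and so $\psi=0$. Hence $V$ is irreducible. By Cartan's classification \cite{KN}, an irreducible linear Lie algebra with nonzero first prolongation is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$, or contains the scalars. Thus $\fg=\mathfrak{sp}(V)$.
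\end{proof}

Trivialize the local system over a small ball of base points, and consider the map
\[
\Phi\colon\{(b,\xi):\xi\in H^{1,0}(A_b)\}\longrightarrow V,\qquad (b,\xi)\mapsto\xi ,
\]
between manifolds of dimension $2n$. It is \'etale at $(b,\xi)$ exactly when $v\mapsto\theta_v\xi$ is an isomorphism. We call such pairs \emph{regular}.

\begin{corollary}\label{regular}
The regular pairs form the complement of a proper analytic subset.
\end{corollary}

\begin{proof}
Take $b$ very general and $\xi\neq0$. It suffices to show that $(b,\xi)$ is isolated in its fibre. Let $\Omega\to\mathcal A$ be the Siegel uniformization of the moduli space of polarized abelian varieties. Let $Z\subset\mathcal A$ be the closure of the period image, and let $\Omega_\xi\subset\Omega$ be the locus where $\xi\in H^{1,0}$. The dimension of $Z$ and the codimension of $\Omega_\xi$ both equal $n$. So $\Omega_\xi\times Z$ meets the graph of $\Omega\to\mathcal A$ in expected dimension zero.

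By \cite[Theorem 1.1]{MPT}, a component of larger dimension projects into a proper weakly special subvariety of $\mathcal A$. The Mumford--Tate group of $A_b$ is $\mathrm{GSp}_{2n}$, so the only such subvariety through $A_b$ is a point.
\end{proof}

\section{Elliptic combs}

\subsection{The teeth}
The monodromy of $\pi'$ is nontrivial. By Lemma~\ref{local}, there is a prime divisor $D$ ruled by rational curves $R$ in fibres of $\pi'$. Put $\rho=0$ if the general $R$ is immersed and $\rho=1$ if it is cuspidal. Let $f\colon\PP^1\to X_0$ be its normalization, and let $\cN_R=f^*T_{X_0}/T_{\PP^1}$.

\begin{lemma}\label{teeth}
For general $R$, the sheaf $\cN_R$ is the sum of $\mathcal O^{2n-2}$, $\mathcal O(-2-\rho)$ and a torsion sheaf of length $\rho$. At a general point $p\in R$, the space $T_pD$ is the $\omega$-orthogonal of $T_pR$, and the trivial summand has fibre $T_pD/T_pR$. The Serre dual of $H^1(\cN_R)$ consists of the forms $\chi\,\omega(f',\cdot)\,d\zeta$, where $\chi\in\langle1\rangle$ if $\rho=0$ and $\chi\in\langle1,\zeta^{-1}\rangle$ if $\rho=1$.
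\end{lemma}

\begin{proof}
Let $L\cong\mathcal O(2+\rho)$ be the saturation of $T_{\PP^1}$ in $f^*T_{X_0}$. Moving $R$ in $D$ gives $2n-2$ sections of $f^*T_{X_0}$. They lie in $L^\perp$, because $\PP^1$ has no holomorphic $1$-forms. Their Gram matrix under $\omega$ is constant, and it is nondegenerate at a general point of $D$. So they trivialize $L^\perp/L$. As $f^*T_{X_0}/L^\perp\cong L^\vee$, the statements follow.
\end{proof}

There is a dense Zariski open subset of the smooth locus of $D$ whose points $p$ lie on a unique ruling curve, smooth at $p$, to which the lemma applies. We call these points \emph{good}.

We have $[R]=\lambda_R\ell'$ and $[D]=\lambda_D\ell'$ with positive rational coefficients. Pairing with $u$ shows that both are at least $1/(c_0q(h))$. Hence the rational number
\begin{equation}\label{kappa}
\kappa=\frac{1}{2m^2q(h)\lambda_R\lambda_D}
\end{equation}
satisfies $0<\kappa\leq c_0^2q(h)/2m^2<1$. It will be the proportion of the intersection points with $D$ at which we attach teeth.

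\subsection{The handle}
Let $A_b$ be a smooth fibre of $\pi$, and view a nonzero $\xi\in H^{1,0}(A_b)$ as a linear form on $\Lie A_b$. Let $e\in\Lie A_b$ be the vector with $\xi(e)=1$ that is orthogonal to $\ker\xi$ for the Hermitian form of $h$.

Suppose that $\xi=\xi_1+\tau\xi_2$ with $\xi_i\in H^1(A_b,\QQ)$ and $\operatorname{Im}\tau>0$. Then $\CC e$ and $\ker\xi$ are the Lie algebras of complementary abelian subvarieties. The first is an elliptic curve isogenous to $\CC/(\ZZ+\tau\ZZ)$. If $(b,\xi)$ is regular, we call any translate $C$ of this curve a \emph{regular elliptic curve}. Varying $\tau$ in $\Phi^{-1}(\xi_1+\tau\xi_2)$, and translating by $y\in\ker\xi$, gives a smooth $n$-dimensional germ $\cT$ of deformations of $C$ with coordinates $(\tau,y)$.

\begin{lemma}\label{handle}
Let $\cN_{\widetilde C}$ be the pullback of the normal bundle of $C$ in $X_0$ to a connected finite \'etale cover $\widetilde C$. Then $h^0(\cN_{\widetilde C})=n$, and the Serre dual of $H^1(\cN_{\widetilde C})$ consists of the forms $\omega(v,\cdot)\,\xi$ with $v\in\Lie A_b$.
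\end{lemma}

\begin{proof}
The bundle is an extension of $T_b\PP^n\otimes\mathcal O$ by the trivial normal bundle of $C$ in $A_b$. The connecting map is induced by the Kodaira--Spencer class:
\[
T_b\PP^n\to\operatorname{Hom}\big(e^\perp,H^{0,1}(C)\big),\qquad w\mapsto(\eta\mapsto\theta_w\eta|_C),
\]
where $e^\perp\subset H^{1,0}(A_b)$ is the annihilator of $e$. Let $Q$ be the polarization on $V$. Up to a nonzero scalar, $\theta_w\eta|_C$ equals $Q(\theta_w\eta,\xi)=-Q(\eta,\theta_w\xi)$. By regularity the connecting map is surjective, so $h^0=h^1=n$. The forms in the statement span an $n$-dimensional space of conormal forms.
\end{proof}

\subsection{Balancing weights}
Suppose that $C$ meets $D$ transversally at good points $p_1,\dots,p_r$. For small $y\in\ker\xi$, the curve $C+y$ meets $D$ at points
\[
p_i+y+\varphi_i(y)\,e ,
\]
where $\varphi_i$ is holomorphic and $\varphi_i(0)=0$. For a good point $p\in A_b$ at which $e$ is transverse to $D$, let $\nu_p$ be the linear form on $\Lie A_b$ with kernel $T_p(D\cap A_b)$ and $\nu_p(e)=1$. Then
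\begin{equation}\label{gradient}
d\varphi_i(0)=-\nu_{p_i}|_{\ker\xi}.
\end{equation}
By \eqref{rankone}, $D|_{A_b}$ is a multiple of $h$. Translation by $y\in\ker\xi$ therefore does not change the restriction of $\mathcal O(D)$ to $C$, and Abel's theorem gives
\begin{equation}\label{abel}
\varphi_1+\dots+\varphi_r=0 .
\end{equation}

\begin{definition}
\emph{Balancing weights} for $C$ are rational numbers $c_1,\dots,c_r\in(0,1)$ with average $\kappa$ such that $\sum c_i\varphi_i$ has a nondegenerate critical point at $y=0$.
\end{definition}

\begin{proposition}\label{weights}
Let $E_0$ be an elliptic curve, let $O\subset X_0$ be a nonempty Euclidean open set, and let $d$ be as in Lemma~\ref{degree}. There is a regular elliptic curve $C$ that is isogenous to $E_0$, meets $O$, lies on no member of $|dh|$, meets $D$ transversally at good points, and has balancing weights.
\end{proposition}

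\begin{proof}
Over a Zariski open subset of $\PP^n$, the divisor $D\cap A_b$ is reduced and its good points are dense. Choose a very general $b$ in this subset such that $A_b$ meets $O$. Since $A_b$ is simple, a component $D_1$ of $D\cap A_b$ is ample, and its Gauss map is dominant \cite[Section 4.4]{BL}. For almost every $\xi$, the following therefore hold:
\begin{itemize}
\item the pair $(b,\xi)$ is regular;
\item there is a good point $p_1\in D_1$, smooth on $D\cap A_b$, with $T_{p_1}D_1=\ker\xi$, and the Gauss map is \'etale at $p_1$;
\item the line $p_1+\CC e$ is dense in $A_b$.
\end{itemize}
As $p$ moves in $D_1$ near $p_1$, the forms $\nu_p|_{\ker\xi}$ fill a neighbourhood of zero. Choose good points $p_2,\dots,p_{2n-1}$ for which these forms are a real basis of $(\ker\xi)^\vee$. The line is dense and $e$ is transverse to $D$ at these points, so after a small perturbation they lie on the line. By density and Lemma~\ref{degree}, the line also contains a point of $O$, and a finite set lying on no member of $|dh|$.

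This finite configuration persists under a small change of $(b,\xi)$, by the implicit function theorem. Let $\tau_0$ be a period of $E_0$. The set $H^1(A_b,\QQ)+\tau_0H^1(A_b,\QQ)$ is dense in $V$ and $\Phi$ is \'etale, so we may move $\xi$ into it. The line then closes up to a regular elliptic curve $C$ isogenous to $E_0$.

Consider the sheets $\varphi_1,\dots,\varphi_{2n-1}$ through the chosen points. The function $\varphi_1$ has a nondegenerate critical point at $0$, and the differentials of the others form a real basis. For each small $y$, there are thus small real numbers $a_i$ such that
\[
\varphi_1+a_2\varphi_2+\dots+a_{2n-1}\varphi_{2n-1}
\]
has a nondegenerate critical point at $y$. Choose $y$ general, so that $C+y$ meets $D$ transversally and only at good points. This is an open condition on $y$. It still holds at the new critical point when we replace the $a_i$ by nearby rational numbers. Replace $C$ by the corresponding translate.

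Put $a_1=1$ and $a_i=0$ for $2n-1<i\leq r$, and let $\bar a$ be the average of $a_1,\dots,a_r$. For a large integer $N$, the numbers $c_i=\kappa+(a_i-\bar a)/N$ are balancing weights by \eqref{abel}.
\end{proof}

\begin{definition}
Let $C$ have balancing weights $c_i$. Let $\widetilde C\to C$ be a connected \'etale cover of degree $M$, with all $Mc_i\in\ZZ$. Choose $Mc_i$ of the points over each $p_i$, and attach at each of them a copy of the normalized ruling curve through $p_i$. The resulting genus one stable map to $X_0$ is a \emph{balanced comb} with handle $\widetilde C$.
\end{definition}

A balanced comb has $k=\kappa\,(\widetilde C\cdot D)$ teeth. Write $[\widetilde C]=\lambda\ell$. By \eqref{pairings} and \eqref{kappa}, its class is
\begin{equation}\label{class}
[\widetilde C]+k[R]=\lambda\Big(\ell+\frac{\ell'}{q(h)}\Big)=\frac{2m\lambda}{q(h)}\,h .
\end{equation}

\section{Smoothing balanced combs}

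Let $S$ be the Kuranishi space of $X_0$, which is smooth of dimension $b_2-2$. Let $S_h\subset S$ be the smooth hypersurface on which $h$ stays of type $(1,1)$. Identify $S$ with a neighbourhood of $0$ in $H^1(T_{X_0})$ in such a way that $S_h$ is linear. Contraction with $\omega$ sends $\sigma\in H^1(T_{X_0})$ to a class $\alpha_\sigma\in H^{1,1}(X_0)$, and $T_0S_h$ is defined by $q(\alpha_\sigma,h)=0$. Since $[R]$ is not proportional to $h$, a general $\sigma\in T_0S_h$ satisfies $\alpha_\sigma\cdot R\neq0$.

\begin{theorem}\label{smoothing}
Let $f_0$ be a balanced comb with handle $\widetilde C$, and let $\sigma_0\in T_0S_h$ satisfy $\alpha_{\sigma_0}\cdot R\neq0$. Fix a neighbourhood of $f_0$ in the space of stable maps over $S$. For all $(j,\sigma,\varepsilon)\in\CC\times T_0S_h\times\CC^*$ close enough to $(j(\widetilde C),\sigma_0,0)$, this neighbourhood contains a map to $X_{\varepsilon\sigma}$ from a smooth genus one curve with invariant $j$. This map is isolated among the maps to $X_{\varepsilon\sigma}$ with the same $j$-invariant.
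\end{theorem}

\begin{proof}
We find local equations for the space of stable maps, compute their linear part, and rescale.\smallskip

\noindent{\sc The equations.}
Let $\cN$ be the quotient of $f_0^*T_{X_0}$ by the tangent sheaf of the nodal source. Number the nodes $1,\dots,k$, and let $r_i$ be the tangent vector of the $i$-th tooth at its node. There is an exact sequence
\[
0\to\cN\to\cN_{\widetilde C}\oplus\bigoplus_i\cN_{R_i}\to\bigoplus_iT_{X_0}/\langle e,r_i\rangle\to0 ,
\]
whose last term is supported at the nodes. By Lemma~\ref{teeth} and transversality, $H^0(\cN_{R_i})$ surjects onto the $i$-th summand of that term. With Lemma~\ref{handle}, we obtain
\[
h^0(\cN)=n+\rho k,\qquad H^1(\cN)=H^1(\cN_{\widetilde C})\oplus\bigoplus_iH^1(\cN_{R_i}),\qquad h^1(\cN)=n+k+\rho k .
\]
Let $P=\CC^k\times H^1(T_{X_0})$, with coordinates $p=(t_1,\dots,t_k,\sigma)$, where $t_i$ smooths the $i$-th node. The Kuranishi space of $f_0$ over $S$ is the zero scheme of a holomorphic germ
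\[
\Psi\colon H^0(\cN)\times P\longrightarrow H^1(\cN).
\]
The comb follows its handle over $\cT$, so the fibre over $p=0$ contains $\cT$. If $\rho=0$, the fibre equals $\cT$, because $\dim\cT=h^0(\cN)$.

Suppose that $\rho=1$. Each tooth has a further first order deformation. It is given by $f+u_ig$ near the cusp, and by the reparametrization $f(\zeta+u_i/\zeta)$ elsewhere. The fibre therefore contains $\cT\times\operatorname{Spec}\CC[u_1,\dots,u_k]/(u_1^2,\dots,u_k^2)$. At second order, the two expressions differ by $u_i^2f''/2\zeta^2$. The resulting obstruction $o_i\in H^1(\cN_{R_i})$ pairs with $\chi\,\omega(f',\cdot)\,d\zeta$ to give
\[
\tfrac12\operatorname{Res}_{\zeta=0}\ \chi\,\omega(g,g')\,d\zeta .
\]
This vanishes for $\chi=1$ and does not vanish for $\chi=\zeta^{-1}$. So the $o_i$ are independent, and by Nakayama's lemma the ideal of the fibre is exactly $(u_1^2,\dots,u_k^2)$.

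In both cases, take coordinates $(x,u)\in\cT\times\CC^{\rho k}$ on $H^0(\cN)$. After multiplying $\Psi$ by an invertible matrix of functions, we have $\Psi=(\Psi',\Psi'')$ with $n+k$ and $\rho k$ components, where
\[
\Psi'(x,u,0)=0,\qquad\Psi''_i(x,u,0)=u_i^2 .
\]

\noindent{\sc The linear part.}
Let $L_x\colon P\to\CC^{n+k}$ be the derivative of $\Psi'$ with respect to $p$ at $(x,0,0)$. Let $\ob_x(p)\in H^1(\cN)$ be the obstruction to deforming the comb $x$ to first order in the direction $p$. If $\rho=0$, then $L_x(p)=0$ exactly when $\ob_x(p)=0$. If $\rho=1$, then $L_x(p)=0$ exactly when some $(x,\eta u,\eta^2p)$ solves $\Psi=0$ modulo $\eta^3$. This says that $\ob_x(p)$ lies in the span of the $o_i$. In both cases, $L_x(p)=0$ if and only if $\ob_x(p)$ is annihilated by the $(n+k)$-dimensional space of forms
\[
\omega(v,\cdot)\,\xi\ \text{ on }\widetilde C,\qquad a_i\,\omega(f',\cdot)\,d\zeta\ \text{ on }R_i\qquad(v\in\Lie A_b,\ a_i\in\CC).
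\]

We compute the pairing. At the $i$-th node, take a coordinate $z$ on the handle with $dz=\xi$, and a coordinate $z'$ on the tooth. In a chart of $X_0$, the map is $f_1(z)+f_2(z')$ with $f_1'(0)=e$ and $f_2'(0)=r_i$. The same formula defines a map on $zz'=t_i$. To first order, it differs from the original map by $t_ir_i/z$ on one branch and by $t_ie/z'$ on the other. Taking residues, the node contributes $t_i\,\omega(v-a_ie,r_i)$.

The deformation of the target contributes the Serre pairing with $f_0^*\sigma$. Absorb a universal constant into $\alpha=\alpha_\sigma$. The $i$-th tooth then contributes $a_i(\alpha\cdot R)$, and the handle contributes $\int_{\widetilde C}\xi\wedge\iota_v\alpha$. By \eqref{rankone}, $\alpha|_{A_b}$ is represented by a multiple of the constant form $h$, for which $\ker\xi$ is orthogonal to $e$. So this integral is $\xi(v)(\alpha\cdot\widetilde C)$. Thus $L_x(p)=0$ means that
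\[
\sum_it_i\,\omega(v-a_ie,r_i)+\xi(v)(\alpha\cdot\widetilde C)+(\alpha\cdot R)\sum_ia_i=0\qquad\text{for all }v,a_1,\dots,a_k .
\]
By Lemma~\ref{teeth} we have $\omega(e,r_i)\neq0$, and $\omega(\cdot,r_i)/\omega(e,r_i)$ is the form $\nu$ at the $i$-th node. Take in turn the coefficient of $a_i$, the vector $v=e$, and the vectors $v\in\ker\xi$. By \eqref{gradient} and \eqref{class}, the condition is equivalent to
\begin{equation}\label{firstorder}
t_i=\frac{\alpha\cdot R}{\omega(e,r_i)},\qquad q(\alpha,h)=0,\qquad(\alpha\cdot R)\ d_y\Big(\sum_{l=1}^rc_l\varphi_l\Big)=0 .
\end{equation}
Here the sheets $\varphi_l$ depend on $\tau$ as well as on $y$, and everything is evaluated at $x=(\tau,y)$.\smallskip

\noindent{\sc Rescaling.}
Let $Z$ be the analytic set of points $(x,u,p,\varepsilon)$ such that
\[
\varepsilon^{-1}\Psi'(x,u,\varepsilon p)=0,\qquad\Psi''(x,u,\varepsilon p)=0 .
\]
These are $n+k+\rho k$ holomorphic equations in $n+\rho k+k+(b_2-2)+1$ variables. Every component of $Z$ therefore has dimension at least $b_2-1$. The locus $\varepsilon=0$ is given by $u=0$ and \eqref{firstorder}. Since the weights are balancing, it contains a point $z_0$ with $x=f_0$ and $\sigma=\sigma_0$.

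For $\varepsilon\neq0$, a point of $Z$ is a stable map to $X_{\varepsilon\sigma}$ of class \eqref{class}. This forces $\varepsilon\sigma\in S_h$. The source is of compact type, so the $j$-invariant of its Jacobian is a holomorphic function on $Z$. We obtain a map
\[
(j,\sigma,\varepsilon)\colon Z\longrightarrow\CC\times T_0S_h\times\CC
\]
to a space of dimension $b_2-1$. The point $z_0$ is isolated in its fibre. Indeed, fixing $j$ fixes $\tau$ locally, the critical point $y=0$ is isolated, and \eqref{firstorder} determines the $t_i$.

The map is therefore finite near $z_0$. By the dimension bound, it sends each neighbourhood of $z_0$ onto a neighbourhood of $(j(\widetilde C),\sigma_0,0)$. All the $t_i$ are nonzero at $z_0$, so the source is smooth at nearby points with $\varepsilon\neq0$. Finiteness gives the last assertion of the theorem.
\end{proof}

\begin{corollary}\label{birational}
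Suppose that no nontrivial deck transformation of $\widetilde C\to C$ preserves the set of nodes. If the neighbourhood in Theorem~\ref{smoothing} is small enough, the smoothed maps are birational onto their images. If $C$ lies on no member of $|dh|$, neither do these images.
\end{corollary}

\begin{proof}
The comb has no nontrivial automorphism, so neither do nearby stable maps. They therefore do not factor through a nontrivial isogeny. Their images are not rational, since a limit of rational curves cannot contain $C$. This proves birationality. The last property is an open condition, because $h^0(dh)$ is constant on $S_h$ by Kodaira vanishing.
\end{proof}

\section{Curves on the general manifold}

\subsection{Proof of Theorems~\ref{thmA} and~\ref{thmB}}
Fix $(X,h)$, $E$ and $d$. Let $W\subset\cM\times\mathbb A^1$ be the smallest subvariety defined over $\Qbar$ that contains $((X,h),j(E))$. It dominates $\cM$. Call a point of $W$ \emph{generic} if it lies on no smaller subvariety defined over $\Qbar$. Any two generic points are conjugate under $\operatorname{Aut}(\CC/\Qbar)$, and our assertions are invariant under this group.

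By Lemma~\ref{dense}, there is a point $((X_0,h),j_0)\in W$ at which $W\to\cM$ is smooth, where $X_0$ is a double fibration whose level satisfies the inequality of Lemma~\ref{degree}. Choose a very general $\sigma\in T_0S_h$, and a holomorphic function $j(\varepsilon)$ with $j(0)=j_0$, so that the arc
\[
\varepsilon\mapsto\big((X_{\varepsilon\sigma},h),\,j(\varepsilon)\big)
\]
lies in $W$ and contains a generic point. Then all but countably many of its points are generic.

Let $E_0$ have invariant $j_0$, and let $C$ be given by Proposition~\ref{weights}. Fix an \'etale map $E_0\to C$ whose degree $M_0$ clears the denominators of the weights. Composing with multiplication by an integer $a$ gives a cover $\widetilde C=E_0\to C$ of degree $M=a^2M_0$.

There are $B=\binom{M}{c_1M}$ choices for the nodes over $p_1$. A deck transformation of prime order $l$ preserves at most $B^{1/l}\leq\sqrt B$ of them. Isomorphic combs differ by a deck transformation. So there are at least $B/M-\sqrt B$ pairwise nonisomorphic balanced combs to which Corollary~\ref{birational} applies. Since $0<c_1<1$, this number grows exponentially in $M$.

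Apply Theorem~\ref{smoothing} to these combs, using disjoint neighbourhoods in the moduli space of stable maps. Choose $\varepsilon$ small enough for all of them, and such that the point of the arc is generic. We obtain distinct isolated curves in $X_{\varepsilon\sigma}$ whose normalizations have invariant $j(\varepsilon)$, and none lies on a member of $|dh|$. Conjugation by an automorphism of $\CC$ turns them into $E$-curves on $X$. This proves Theorem~\ref{thmA}.

By \eqref{class}, the degree of these curves is a fixed multiple of $M$. Consecutive values of $M=a^2M_0$ have bounded ratio, so the lower bound in Theorem~\ref{thmB} follows.

For the upper bound, embed $X$ in $\PP^N$ by a multiple of $h$, so that it is cut out by forms of some degree $d_0$. Consider maps $E\to X$ of degree $\delta'$ in this embedding. Up to translation, the pullback of $\mathcal O(1)$ is a fixed line bundle $L$. Each isolated $E$-curve then gives an isolated point of a subscheme of $\PP(H^0(L)^{N+1})$ that is cut out by forms of degree $d_0$. By B\'ezout's theorem there are at most $d_0^{(N+1)\delta'}$ such points. Summing over $\delta'$ completes the proof.\qed

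\subsection{Proof of Theorem~\ref{thmC}}
Cover $\cM$ by countably many polarized Kuranishi families $\mathcal X\to U$. Let $O$ run through a countable basis of open sets of $\mathcal X$, and let $J$ run through the closed discs of integer radius about $0$ in $\CC$. Let $G(O,J)$ be the set of $s\in U$ such that either $X_s$ misses $O$, or $O$ meets an $E$-curve of $X_s$ for every $E$ with $j(E)\in J$. It suffices to show that each $G(O,J)$ has dense interior.

Let $U'$ be an open set that meets the image of $O$. By Lemma~\ref{dense}, it contains a double fibration $X_0$ of large level that meets $O$. Fix $\sigma_0$ as in Theorem~\ref{smoothing}. For each $j_0\in J$, the construction above gives a balanced comb without automorphisms whose handle meets $O$ and has invariant $j_0$. Theorem~\ref{smoothing} and Corollary~\ref{birational} produce the required curves for all $(j,\sigma,\varepsilon)$ near $(j_0,\sigma_0,0)$ with $\varepsilon\neq0$. Since $J$ is compact, one nonempty open set of points $\varepsilon\sigma\in U'$ serves for all $j\in J$.\qed

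\subsection{Two consequences}

\begin{corollary}
In the situation of Theorem~\ref{thmA}, the products $C^r$, where $C$ runs through the $E$-curves, are Zariski dense in $X^r$ for every $r$.
\end{corollary}

\begin{proof}
A proper closed subset of $X^r$ lies in the zero locus of a nonzero element of $H^0(X,dh)^{\otimes r}$ for some $d$. If restriction to $C$ is injective on $H^0(X,dh)$, this element does not vanish on $C^r$.
\end{proof}

\noindent Fano varieties of lines on cubic fourfolds form a locally complete polarized family \cite{BD}, so Theorem~\ref{thmA} also gives the following.

\begin{corollary}
Let $Y\subset\PP^5$ be a very general cubic fourfold and let $E$ be any elliptic curve. The one-parameter families of lines on $Y$ that are birational to $E$ are Zariski dense in the variety of all lines on $Y$.
\end{corollary}

\end{document}
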